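\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\swapnumbers
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
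\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}

\title[Eigensystems outside the middle degree]
{The Hecke eigensystems outside the middle degree in the mod $p$
cohomology of $U(2,1)$-Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which mod $p$ Galois representations occur outside the middle
degree in the cohomology of the $U(2,1)$-Shimura varieties attached to a
division algebra $D$ over an imaginary quadratic field, allowing arbitrary
level and coefficients. This is the optimal form of a vanishing theorem of
Emerton and Gee. Apart from those already seen in degree zero, the
representations come from theta series and satisfy a congruence at each place
ramified in $D$. Degrees one and three require different congruences.
\end{abstract}

\maketitle

Emerton and Gee \cite{EG} proved that the mod $p$ cohomology of a projective
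$U(2,1)$-Shimura variety, localised at a maximal ideal $\m$ of the Hecke
algebra, lives in degree $2$ when $\rho_\m$ has large image and is irreducible
and $1$-regular at $p$. In this paper we replace their hypotheses by a
condition that is both necessary and sufficient.

Let $F$ be an imaginary quadratic field, and let $D$ be a central division
algebra of degree $3$ over $F$, with an involution of the second kind of
signature $(2,1)$. Let $p$ be an odd prime, unramified in $F$, such that $D$
splits above $p$. (This includes the setting of \cite{EG}, where $p$ splits in
$F$.) The places at which $D$ ramifies come in conjugate pairs, with invariants
$1/3$ and $2/3$. Let $\Sigma$ be the set of places of invariant $2/3$.

Say that a continuous semisimple $\rho:G_F\to\GL_3(\overline\F_p)$ \emph{occurs
in degree $i$} if it is associated to some $\m$ with $H^i(X,\cF)_\m\neq0$, for a
Shimura variety $X$ attached to $D$ of some level and a canonical local system
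$\cF$ on $X$. Write $\omega$ for the mod $p$ cyclotomic character and $c$ for
complex conjugation. We say that $\rho$ is of \emph{trivial type} if
\[\rho\cong\eta\otimes(1\oplus\omega^{-1}\oplus\omega^{-2}),\qquad \eta\eta^c=1 .\]
A \emph{theta pair} is a pair of characters $\chi,\psi:G_F\to\overline\F_p^\times$ with
\[\chi\chi^c=\omega^{-1},\qquad \psi\psi^c=\omega^{-2},\]
and we then put $\rho(\chi,\psi)=\chi\oplus\chi\omega^{-1}\oplus\psi$.

\begin{ithm}\label{A}
Let $\rho:G_F\to\GL_3(\overline\F_p)$ be continuous and semisimple.
\begin{enumerate}
\item $\rho$ occurs in degree $0$ (equivalently, in degree $4$) if and only if
it is of trivial type.
\item $\rho$ occurs in degree $1$ if and only if it is of trivial type, or
$\rho\cong\rho(\chi,\psi)$ for a theta pair such that $\psi=\chi\omega^{-2}$ on
$G_{F_u}$ for every $u\in\Sigma$.
\item $\rho$ occurs in degree $3$ if and only if it is of trivial type, or
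$\rho\cong\rho(\chi,\psi)$ for a theta pair such that $\psi=\chi\omega$ on
$G_{F_u}$ for every $u\in\Sigma$.
\end{enumerate}
In each case, a representation that occurs does so with constant coefficients.
\end{ithm}

(The two implications are Theorems \ref{vanishing} and \ref{nonvanishing}, and
the normalisations are fixed in \S\ref{setup}. The proof also produces a Galois
representation for every $\m$ that appears outside degree $2$, so no eigensystem
is left out.)

The second family is always infinite, and it carries a great deal of torsion.

\begin{ithm}\label{B}
Infinitely many theta pairs, even up to twist, satisfy the condition of
Theorem~\ref{A}(2). Fix one, and let $\m$ correspond to $\rho(\chi,\psi)$.
\begin{enumerate}
\item The exponent of the torsion in $H^2(X,\overline\Z_p)_\m$ is unbounded as
the level of $X$ varies.
\item Suppose that $p\geq5$ and that $p\nmid\ell^3-1$ for some prime $\ell$
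below $\Sigma$. Then $H^3(X,\cF)_\m=0$ for all $X$ and $\cF$, although
$H^1(X,\overline\F_p)_\m\neq0$ for some $X$.
\end{enumerate}
\end{ithm}

We do not determine the levels at which a given $\rho$ occurs, and we prove
nothing about $U(n-1,1)$ for $n>3$.

\smallskip
{\bf Comparison with characteristic zero.}
Rogawski proved that $H^1(X,\Q)=0$ for these surfaces \cite[Thm.~15.3.1]{Ro90}.
As is noted in \cite{EG}, congruence covers nevertheless give classes in
$H^1(X,\overline\F_p)$. Those classes are of trivial type, and Theorem~\ref{A}
identifies all the other eigensystems. They have the shape suggested by
Arthur's conjectures, but they are reductions of parameters of theta series,
which have no transfer to the unitary group of $D$ in characteristic zero. By
Theorem~\ref{B}(2) there is in general no Hecke-equivariant isomorphism between
$H^1$ and $H^3$ modulo $p$. Thus the hypothetical Lefschetz isomorphisms
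discussed in the introduction of \cite{Ko20} do not always exist.

\smallskip
{\bf The method.}
At a place of $\Sigma$ the components of the special fibre are ruled surfaces.
The rulings join each point to its image under a twist of Frobenius, and this
forces the local conditions. For the converse we begin with a theta series
modulo $p^m$ on a definite unitary group, and introduce the ramified places one
at a time. At the conjugate of a place of $\Sigma$, Drinfeld's uniformisation
turns a form on a definite group into a vertical divisor, and then into a class
in $H^1$. Restriction to the supersingular locus at an inert prime turns this
class back into a form on a definite group. Each step loses a bounded power of
$p$, so $m$ has to be large. We arrange this with Taylor--Wiles primes.

\smallskip
{\bf Remarks on earlier work.}
Koshikawa \cite{Ko20} showed that irreducibility of $\rho_\m$ already implies
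the vanishing theorem of \cite{EG}; see also \cite{Bo23b}. Vanishing for generic
$\m$ is due to Boyer \cite{Bo19} and Caraiani--Scholze \cite{CS}, and has been
extended in \cite{Ko21,YZ}, among other places. None of these results gives
vanishing in degree $1$ or $3$ when $\rho_\m$ contains
$\chi\oplus\chi\omega^{-1}$. The first part of Corollary~\ref{shape}, which
reduces us to that case, is in substance a combination of Boyer's theorem on
Frobenius eigenvalues (as stated in \cite{Ko20}) with an argument of Koshikawa.
The main new points are the conditions at $\Sigma$ and the converse.

The bad reduction of these surfaces was studied by Rapoport and Zink
\cite{RZ82}, and we claim no novelty for its geometry. The intersection numbers
in \S\ref{DI} go back to Mumford \cite{Mu}. The idea of alternating between
definite and indefinite groups is borrowed from the work of Ribet \cite{Ri} and
Bertolini--Darmon \cite{BD} on Shimura curves. Our auxiliary primes are those of
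\cite{TW}, with the level structures of \cite{CHT}.

\smallskip
{\bf Conventions.}
We put $k=\overline\F_p$. Cohomology is geometric \'etale cohomology. The letter
$R$ denotes either $k$ or $\cO/p^m$, where $\cO$ is the ring of integers of a
sufficiently large finite extension of $\Q_p$. Frobenius elements are geometric,
and correspond to uniformisers under class field theory. Thus
$\omega(\Frob_w)=\ell^{-1}$ if $w$ lies over a split prime $\ell\neq p$. Our
hypotheses imply that $\omega$ has even order $p-1$ on $G_F$. We write $\delta$
for the quadratic character of $F/\Q$, and $\sigma$ for the Witt vector
Frobenius. For $\epsilon=\pm1$, the division algebra of invariant $\epsilon/3$
over $\Q_\ell$ has maximal order $\Z_{\ell^3}[\Pi]$, with $\Pi^3=\ell$ and
$\Pi a=\sigma^\epsilon(a)\Pi$.

\section{Cohomology in degree one and reduction modulo $\ell$}

\subsection{The Shimura varieties}\label{setup}
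Let $G_{/\Q}$ be the group of $g\in D^\times$ for which $gg^*$ is a rational
scalar. Let $U$ be the subgroup on which $gg^*=1$, and let
$Z=\operatorname{Res}_{F/\Q}\mathbb G_m$ be the centre of $G$. The map
$\nu(g)=\mathrm{Nrd}(g)/gg^*$ identifies $G/G^{\mathrm{der}}$ with
$\operatorname{Res}_{F/\Q}\mathbb G_m$. Hence $G$ satisfies the Hasse principle,
and $\nu$ identifies the set of geometric components of the tower of Shimura
varieties with $F^\times\backslash\A_F^{\infty,\times}$.

For sufficiently small $K\subset G(\A^\infty)$, the projective surface $X(K)$
classifies abelian varieties $A$ of dimension $9$ with an action of
$B=D^{\mathrm{op}}$, a polarisation and a level structure \cite{Kot}. We make it
an $F$-scheme in such a way that $x\in F$ has characteristic polynomial
$(t-x)^6(t-\bar x)^3$ on $\Lie A$. This choice has no effect on the Hecke action.
The group $G(\A^\infty)$ acts on the tower on the right, and on its cohomology on
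the left. A smooth finite-dimensional $k$-representation $V$ of $K$ defines a
\emph{canonical local system} $\cF_V$ on $X(K)$.

Choose $N$, divisible by $p$, such that $K$ is hyperspecial and acts trivially on
$V$ at each prime not dividing $N$. Let $\ell=w\bar w$ be a split prime with
$\ell\nmid N$. Identify $U(\Q_\ell)$ with $D_w^\times\cong\GL_3(F_w)$, and let
$T_w^{(i)}$ be the operator of the double coset of $\diag(\ell1_i,1_{3-i})$. Let
$\T$ be the polynomial algebra on these operators over $\overline\Z_p$ (or over
$\cO$). A semisimple representation $\rho_\m$ is \emph{associated} to a maximal
ideal $\m$ of $\T$ if, for almost all such $w$, the characteristic polynomial of
$\rho_\m(\Frob_w)$ is the reduction of
\[P_w(t)=t^3-T_w^{(1)}t^2+\ell T_w^{(2)}t-\ell^3T_w^{(3)}.\]
We enlarge $N$ whenever we shrink $K$, and keep the notation $\m$. We call $\m$
of trivial type if it has an associated representation of trivial type.

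If $w$ lies over a prime $\ell$ unramified in $F$, let $\varpi_w\in Z(\A^\infty)$
be $\ell$ at $w$ and $1$ elsewhere. For split $\ell$ put
$S_w=\varpi_w\varpi_{\bar w}^{-1}$; this is $T_w^{(3)}$ when $\ell\nmid N$. The
centre acts on cohomology through
$F^\times\backslash\A_F^{\infty,\times}=G_F^{\mathrm{ab}}$. \emph{We always let
$G_F$ act by the product of its natural action and this central action.} Thus a
Frobenius element at $w$ acts by $\Phi_w=\Frob_w\cdot\varpi_w$. For split $\ell$ we put
\[\Theta_w=\Phi_w^3S_w^{-1}.\]

\begin{lemma}\label{basic}
\begin{enumerate}
\item If $\rho$ occurs in degree $i$, then $\rho^c\cong\rho^\vee\otimes\omega^{-2}$,
and $\rho^c$ occurs in degree $4-i$ with the dual coefficients.
\item As $K$ varies, the eigensystems in $H^0(X(K),k)$ are exactly those of
trivial type. If $\eta\eta^c=1$, then cup product with a suitable invertible
class in $H^0$ replaces $\rho_\m$ by $\rho_\m\otimes\eta$.
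\item Suppose that $\m$ is not of trivial type. Let $K'\subset K$ be an open
normal subgroup acting trivially on $V$. Then $H^0(X(K),\cF_V)_\m=0$ and
\[H^1(X(K),\cF_V)_\m=\bigl(H^1(X(K'),k)_\m\otimes V\bigr)^K.\]
The same holds with constant coefficients $R$.
\item If $(\chi,\psi)$ is a theta pair, then $\psi/\chi$ is not a power of
$\omega$. In particular $\rho(\chi,\psi)$ is not of trivial type.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $T_{\bar w}^{(i)}=S_w^{-1}T_w^{(3-i)}$, and this is the adjoint of
$T_w^{(i)}$ for Poincar\'e duality. This gives (1).

The simple subquotients of $H^0$ of the tower are the characters $\lambda\circ\nu$,
where $\lambda$ is a character of $F^\times\backslash\A_F^{\infty,\times}$. Cup
product with $\lambda\circ\nu$ multiplies $T_w^{(i)}$ by $\eta(\Frob_w)^i$, where
$\eta=\lambda/\lambda^c$. On the class $1$ we have
$P_w=(t-1)(t-\ell)(t-\ell^2)$. Conversely, suppose that $\eta\eta^c=1$. Then
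$\eta|_{\A^\times}$ is $1$ or $\delta$. It is trivial on $\mathbb R^\times$, so it
is $1$. Thus $\eta$ factors through $x\mapsto x/\bar x$, and extending the
resulting character gives $\lambda$ with $\eta=\lambda/\lambda^c$. This proves (2).

Part (3) follows from (2) and the Hochschild--Serre spectral sequence. Finally,
$\psi/\chi=\omega^j$ would give $\omega^{2j+1}=1$, whereas $\omega$ has even order.
\end{proof}

Let $f$ be a $\GL_3(\cO_{F_w})$-fixed vector in a representation of $\GL_3(F_w)$,
where $w$ lies over a split prime $\ell$. For a lattice $L=g\cO_{F_w}^3$ put
$f[L]=gf$. Take $L_0=\cO_{F_w}^3$ and a lattice $L_2$ with
$L_0/L_2\cong\F_\ell^2$. For a unit $a$ define
\[\nabla_{w,a}f=\sum_{L_0\supsetneq L_1\supsetneq L_2}f[L_1]
-af[L_0]-\ell a^{-1}f[L_2].\]
If this vanishes, then by translation the same identity holds for every pair of
lattices with quotient $\F_\ell^2$.

\subsection{Integral models}\label{models}
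Let $\ell=w\bar w$ be a split prime different from $p$. Let $K=K_\ell K^\ell$,
with $K_\ell$ maximal compact and $K^\ell$ sufficiently small. The moduli problem
has a projective model $\cX$ over $\cO_{F_w}$; see \cite[Ch.~6]{RZ96}, and
\cite[\S5]{Kot} for the properness argument. Let $Y$ be its geometric special
fibre. The $\ell$-divisible group $H=A[\bar w^\infty]$ has height $9$ and
dimension $3$, and $A[w^\infty]$ is its dual. So the local theory involves only
$H$ with its $\cO_B$-action, and needs no restriction on $\ell$.

Passing to perfections does not change cohomology. Over a perfect ring,
$\ell$-divisible groups are equivalent to their covariant Dieudonn\'e modules
\cite[Thm.~D]{La}. Let $M$ be the module of $H$, so that $\Lie H=M/VM$. Any other
$\cO_B$-stable Dieudonn\'e lattice in $M[1/\ell]$ satisfying the determinant
condition gives another point of $Y$: modify $H$ and its dual accordingly, and
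transport the polarisation and the level structure. In these terms $\Phi_w$ is
pull-back along $M\mapsto V^{-1}M$, which divides $H$ by the kernel of Frobenius.
Likewise $S_w$ is pull-back along $M\mapsto\ell^{-1}M$.

The following standard fact applies to any projective strictly semistable scheme
over $\Z_\ell$, with generic fibre $X$ and geometric special fibre $Y$. Let $\Div$
be the free $R$-module on the irreducible components of $Y$, and let $\Div^0$ be
the kernel of the cycle class map $\Div\to H^2(Y,R(1))$. It contains $H^0(Y,R)$,
the span of the connected components.

\begin{lemma}\label{gysin}
The inertia group $I$ acts unipotently on $H^1(X,R)$. We have $H^0(X,R)=H^0(Y,R)$,
and there is a natural exact sequence
\[0\to H^1(Y,R)\to H^1(X,R)^I\xrightarrow{\ \partial\ }
\bigl(\Div^0/H^0(Y,R)\bigr)(-1)\to0.\]
\end{lemma}

\begin{proof}
Inertia acts trivially on the sheaves of nearby cycles \cite{RZ82}, which gives
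unipotence. The statement about $H^0$ holds because $Y$ is reduced. Write $X'$ for
the base change of $X$ to $\Q_\ell^{\mathrm{ur}}$. Purity and proper base change
give an exact sequence
\[0\to H^1(Y,R)\to H^1_{\mathrm{abs}}(X',R)\to\Div^0(-1)\to0,\]
whose middle term is the cohomology of the scheme $X'$ itself. Since $I$ has
$p$-cohomological dimension one, $H^1(X,R)^I$ is the quotient of that term by
$H^1(I,H^0(X,R))$. This subgroup is spanned by the Kummer classes of $\ell$ on the
connected components, so it maps isomorphically onto $H^0(Y,R)(-1)$.
\end{proof}

\subsection{Split primes of good reduction}
Assume that $\ell=w\bar w$ does not divide $N$. Then $Y$ is smooth, and $H$
corresponds under Morita equivalence to a one-dimensional group $\cG$ of height
$3$. The non-ordinary locus $C\subset Y$ is a smooth curve, and the supersingular
points form a finite subset of $C$ \cite[\S III.4]{HT}. Let $C^\circ$ be their
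complement in $C$. The surface $Y\setminus C$ is affine, because the Hasse
invariant is a section of an ample bundle. Thus $H^1_c(Y\setminus C,k)=0$, and
\begin{equation}\label{inj}
H^1(X(K),k)=H^1(Y,k)\hookrightarrow H^1(C,k)\hookrightarrow H^1(C^\circ,k).
\end{equation}

For $i=1,2$, let $\cX^{(i)}$ classify subgroups of order $\ell^i$ in $\cG[\ell]$.
Let $\pi_1,\pi_2:\cX^{(i)}\to\cX$ be the maps that forget the subgroup and divide
by it. These schemes, and the Iwahori-level scheme classifying flags of subgroups,
are strictly semistable (\cite[Ch.~3]{RZ96}, \cite[\S3]{TY}). In particular they
are regular, so the finite maps between them are flat. We have
$T_w^{(i)}=\mathrm{tr}_{\pi_1}\circ\pi_2^*$, and the trace along a finite flat map
commutes with base change.

\begin{prop}\label{hecke}
As polynomials with coefficients in $\operatorname{End}H^1(X(K),k)$,
\[P_w(t)=(t-\Phi_w)(t-\ell\Phi_w)(t-\ell^2S_w\Phi_w^{-2}).\]
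\end{prop}

\begin{proof}
By \eqref{inj} we may compute on the perfection of $C^\circ$. There
$\cG=\cG^\circ\times\cG^{\mathrm{et}}$, with factors of heights $2$ and $1$, and
$\cG^\circ[\ell]=\ker\Fr^2$. The reduced fibre of each $\cX^{(i)}$ consists of two
sections, as follows.
\[
\begin{array}{c|c|c|c}
i&\text{subgroup}&\text{multiplicity}&\pi_2^*\\ \hline
1&\ker\Fr&\ell+1&\Phi_w\\
1&\cG^{\mathrm{et}}[\ell]&\ell^2&S_w\Phi_w^{-2}\\
2&\cG^\circ[\ell]&1&\Phi_w^2\\
2&\ker\Fr\times\cG^{\mathrm{et}}[\ell]&\ell^2+\ell&S_w\Phi_w^{-1}
\end{array}
\]
To find the multiplicities, lift a point to characteristic zero. Then count lines
and planes in $\F_\ell^3$ according to their position relative to the plane given
by $\cG^\circ$. Hence
\[T_w^{(1)}=(\ell+1)\Phi_w+\ell^2S_w\Phi_w^{-2},\qquad
T_w^{(2)}=\Phi_w^2+(\ell^2+\ell)S_w\Phi_w^{-1},\]
which is the assertion.
\end{proof}

\begin{lemma}\label{three}
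Let $\xi\in H^1(X(K),k)$ be a non-zero eigenvector of $\Phi_w$, $\Phi_{\bar w}$ and
$S_w$, with eigenvalues $a$, $b$ and $z$. Then $a^3=z$, or $b^3=z^{-1}$, or
$ab=\ell$.
\end{lemma}

\begin{proof}
Suppose that none of these holds. The class $\nabla_{w,a}\xi$ lives on the generic
fibre of $\cX^{(2)}$. Using the trace from Iwahori level, the same formula defines
a class $\xi'$ on the special fibre $Y^{(2)}$ that maps to it. The preimage
$C^{(2)}$ of $C$ is the union of the closures of the two sections in the table.
Each has the same perfection as $C$, and they meet only above supersingular points.
The restrictions of $\xi'$ to them are $\xi$ times
\[(\ell+1)a-a-\ell a^{-1}\cdot a^2=0
\quad\text{and}\quad
(a+\ell za^{-2})-a-\ell a^{-1}\cdot za^{-1}=0 .\]
By Mayer--Vietoris, $\xi'|_{C^{(2)}}$ comes from a function on the supersingular
points. At these points $\ker\Fr^3=\cG[\ell]$, so $\Theta_w$ fixes
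$\xi'|_{C^{(2)}}$. But $\Theta_w\xi'=a^3z^{-1}\xi'$, and so $\xi'|_{C^{(2)}}=0$. The
surface $Y^{(2)}\setminus C^{(2)}$ is smooth and affine, whence $\xi'=0$. Thus
\[\textstyle\sum\xi[L_1]=a\xi[L_0]+\ell a^{-1}\xi[L_2].\]
The same argument applies at $\bar w$. Passing from $w$ to $\bar w$ replaces
lattices by their duals, so it gives
\[\textstyle\sum\xi[L_1]=b\xi[L_2]+\ell b^{-1}\xi[L_0].\]
Subtracting, and using $ab\neq\ell$, we get $\pi_2^*\xi=(a/b)\pi_1^*\xi$. By
Lemma~\ref{gysin} this also holds on $Y^{(2)}$. Restricting to the two sections
gives $a^2=a/b=za^{-1}$, a contradiction.
\end{proof}

\begin{cor}\label{shape}
Let $W$ be a simple subquotient of $H^1(X(K),k)_\m$ for the commuting actions of
$\T$, $Z(\A^\infty)$ and $G_F$.
\begin{enumerate}
\item $W$ is one-dimensional. Let $G_F$ act by $\chi$ and the centre by $\zeta$,
and put $s=\zeta/\zeta^c$ and $\psi=s\chi^{-2}\omega^{-2}$. Then
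$\chi\oplus\chi\omega^{-1}\oplus\psi$ is associated to $\m$.
\item If $W$ is a submodule, then either $\m$ is of trivial type or
$(\chi,\psi)$ is a theta pair.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Both $\T$ and the centre act on $W$ by scalars. If $\ell\equiv1\bmod p$, then
Proposition~\ref{hecke} shows that each eigenvalue of $\Phi_w$ on $W$ is a multiple
root of the cubic $P_w\bmod\m$. So there is only one eigenvalue. By Chebotarev's
theorem, the same is true of every element of $G_{F(\zeta_p)}$. The image of this
group is therefore the product of a group of scalars and a $p$-group. The
$p$-group is normal in the image of $G_F$, so it is trivial by irreducibility.
Since $F(\zeta_p)/F$ is cyclic, the image of $G_F$ is abelian, and $\dim W=1$. The
last assertion is Proposition~\ref{hecke}.

(2) Put $\kappa=\chi\chi^c\omega$. By Lemma~\ref{basic}(1), $\rho_\m$ also contains
$\chi\kappa^{-1}$ and $\chi\kappa^{-1}\omega^{-1}$. One of these must be $\chi$ or
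$\chi\omega^{-1}$, so $\kappa\in\{1,\omega,\omega^{-1}\}$.

If $\kappa=1$, then $(\chi,\psi)$ is a theta pair. If $\kappa=\omega^{-1}\neq\omega$,
then $\psi=\chi\omega$, and $\m$ is of trivial type with $\eta=\chi\omega$. If
$\kappa=\omega$, then $\chi\chi^c=1$, so that $ab=1$ in Lemma~\ref{three}. That
lemma shows that $\chi^3=s$ outside the kernel of $\omega$, and hence everywhere.
Then $\psi=\chi\omega^{-2}$, and $\m$ is of trivial type with $\eta=\chi$.
\end{proof}

\subsection{The places ramified in $D$}\label{ramified}
Keep the notation of \S\ref{models}, and assume now that $D_w$ is a division
algebra. The algebra $B_{\bar w}$ acting on $H$ has invariant $\epsilon/3$, where
$\epsilon=-1$ if $w\in\Sigma$ and $\epsilon=1$ if $\bar w\in\Sigma$. Write
$M=\bigoplus_{i\in\Z/3}M_i$, where $\Z_{\ell^3}$ acts on $M_i$ through
$\sigma^{-i}$. Then $VM_i\subset M_{i+1}$ and $\Pi M_i\subset M_{i+\epsilon}$. The
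determinant condition says that each $M_{i+1}/VM_i$ is a line bundle. As $\Pi$
commutes with $V$, its three cokernels have equal rank, so they are line bundles
too. Put
\[\Lambda_j=\Pi^jM_{-\epsilon j}\subset M_0[1/\ell],\qquad\phi=\Pi^{-\epsilon}V.\]
To give $M$ is then to give a decreasing chain of lattices with
$\Lambda_{j+3}=\ell\Lambda_j$ and $\phi\Lambda_j\subset\Lambda_{j-\epsilon}$, such
that $\Lambda_j/\Lambda_{j+1}$ and $\cL_j=\Lambda_{j-\epsilon}/\phi\Lambda_j$ are
line bundles. The operator $\Theta_w$ is induced by
$\Lambda_j\mapsto\ell^{1-\epsilon}\phi^{-3}\Lambda_j$.

The $\cL_j$ are the three summands of $\Lie H$, and $\Pi$ induces maps
$\cL_{j+1}\to\cL_j$. After unramified base change, the local model of $\cX$ is the
Iwahori local model for $\GL_3$ and the cocharacter $(1,0,0)$, for either value of
$\epsilon$ \cite[Ch.~3]{RZ96}. Hence $\cX$ is strictly semistable, and $Y$ is the
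union of the smooth divisors $Y_j$ ($j\in\Z/3$) cut out by these maps. Explicitly,
\begin{equation}\label{Yj}
Y_j=\{\phi\Lambda_j=\Lambda_{j+1-\epsilon}\},\qquad
\cO_\cX(Y_j)\cong\cL_j\otimes\cL_{j+1}^{-1}.
\end{equation}
We write $Y_{ij}$ and $Y_{012}$ for the intersections. Bundles on the perfection of
a projective curve have degrees in $\Z[1/\ell]$. Since $\phi$ is
$\sigma^{-1}$-linear, applying it divides degrees by $\ell$.

\begin{prop}\label{ruled}
Let $u\in\Sigma$ lie over $\ell$, and let $K_\ell$ be maximal compact. Then
$\Theta_u$ acts unipotently on $H^1(X(K),k)^{I_u}$.
\end{prop}

\begin{proof}
Take $w=u$, so that $\epsilon=-1$. We work with perfections throughout. Define an
automorphism $\Psi$ of $Y$ by sending the chain $(\Lambda_j)_j$ to
$(\phi\Lambda_{j-2})_j$. It maps $Y_j$ to $Y_{j+2}$ and fixes each point of
$Y_{012}$. Moreover $\Psi^{-3}$ induces $\Theta_u$. Everything below is invariant
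under shifting the indices.

\emph{Step 1: $\Psi^*\xi$ and $\xi$ agree on each $Y_j$, for $\xi\in H^1(Y,k)$.}
On $Y_0$ we have $\phi\Lambda_0=\Lambda_2$. So we may replace $\Lambda_1$ by any
lattice $\Lambda_1'$ strictly between $\Lambda_0$ and $\Lambda_2$: the conditions
$\phi\Lambda_0\subset\Lambda_1'$ and $\phi\Lambda_1'\subset\Lambda_2$ are automatic.
This defines a map $h:P\to Y_0$ from the $\mathbb P^1$-bundle
$P=\mathbb P(\Lambda_0/\Lambda_2)$ over $Y_0$. Consider the three sections
\[\Lambda_1'=\Lambda_1,\qquad\Lambda_1'=\phi^{-1}\Lambda_3,\qquad
\Lambda_1'=\phi\Lambda_{-1}.\]
Their composites with $h$ are the identity and two maps $r,r':Y_0\to Y_0$. By
\eqref{Yj}, the second section is $h^{-1}(Y_1)$ and the third is $h^{-1}(Y_2)$.
The definition of $\Psi$ gives $\Psi\circ r=r'$. All sections of a
$\mathbb P^1$-bundle induce the same map on $H^1$, so
\[\xi|_{Y_0}=r'^*\xi=r^*\Psi^*\xi=(\Psi^*\xi)|_{Y_0}.\]

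\emph{Step 2: $\Psi^3$ preserves each component of each $Y_{ij}$.}
It is enough to show that every component $C$ of $Y_{01}$ meets $Y_2$. Let $d_j$ be
the degree of $\Lambda_j/\Lambda_{j+1}$ on $C$. On $C$, the map $\phi$ carries
$\Lambda_0,\Lambda_1,\Lambda_3$ to $\Lambda_2,\Lambda_3,\Lambda_5$. Hence
\[d_2=d_0/\ell,\qquad d_0+d_1=(d_1+d_2)/\ell,\]
and $\cL_0,\cL_1,\cL_2$ have degrees $d_1,d_2,d_1/\ell$. If $C$ misses $Y_2$, then
$\cL_0\cong\cL_2$ on $C$. This gives $d_1=0$, and then $d_0=d_2=0$. So $\Lie H$ and
$M/\ell M$ have degree zero, and therefore so do $\Lie H^\vee$ and $\Lie A$. This
contradicts the ampleness of the Hodge bundle.

The kernel of $H^1(Y,k)\to\bigoplus H^1(Y_j,k)$ is a subquotient of
$\bigoplus H^0(Y_{ij},k)$. So Steps 1 and 2 show that $\Theta_u$ is unipotent on
$H^1(Y,k)$.

\emph{Step 3: $\Theta_u$ is trivial on $(\Div^0/H^0(Y,k))(-1)$.}
Regard $f\in\Div^0$ as a triple of locally constant functions $f_j$ on the $Y_j$.
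Let $df$ be the function on $\coprod Y_{j,j+1}$ given by $f_{j+1}-f_j$. The kernel
of $f\mapsto df$ is $H^0(Y,k)$. By Step 2, $\Theta_u$ therefore acts trivially on
$\Div^0/H^0(Y,k)$, and by $\ell^3$ on its Tate twist.

On the fibre of $P$ over a point $y\in Y_{01}$, the bundles
$\cL_0=\Lambda_1'/\Lambda_2$, $\cL_1=\phi(\Lambda_0/\Lambda_1')$ and $\cL_2$ have
degrees $-1$, $\ell^{-1}$ and $0$. By \eqref{Yj}, the divisors $Y_0,Y_1,Y_2$ have
degrees $-1-\ell^{-1}$, $\ell^{-1}$ and $1$ there. The fibre meets $Y_1$ only at $y$
and $Y_2$ only at $\Psi y$, and $f_0$ is constant on it. Since $f$ has degree zero
on the fibre,
\[\ell^{-1}(f_1-f_0)(y)=(f_0-f_2)(\Psi y).\]
That is, $df\circ\Psi=\ell^{-1}df$. Step 2 now gives $(\ell^3-1)df=0$, as required.

The proposition follows from Lemma~\ref{gysin}.
\end{proof}

\subsection{Drinfeld's uniformisation}\label{drinfeld}
Let $u\in\Sigma$ lie over $\ell$, and take $w=\bar u$. Then $\epsilon=1$, and
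$H=A[u^\infty]$ is a special formal module in the sense of Drinfeld \cite{Dr}. Let
$\cM$ be the space of such modules with a quasi-isogeny, of any height, to a fixed
one. By \cite[Thms.~6.30 and 6.50]{RZ96}, the formal completion of $\cX$ over
$W(\overline\F_\ell)$ is
\begin{equation}\label{unif}
G^-(\Q)\backslash\bigl(\cM\times\Q_\ell^\times/\Z_\ell^\times
\times G(\A^{\ell,\infty})/K^\ell\bigr),
\end{equation}
compatibly with the action of $G(\A^{\ell,\infty})$. Here $G^-$ is the inner form of
$G$ that is compact modulo centre at infinity, split at $\ell$, and unchanged
elsewhere. If $K_\ell$ is instead a principal congruence subgroup, the generic fibre
has the corresponding description in terms of Drinfeld's coverings of $\cM$
\cite[Thm.~6.36]{RZ96}.

\begin{lemma}\label{unipotent}
If $K=K_\ell K^\ell$ with $K_\ell$ a pro-$\ell$ principal congruence subgroup, then
$G^{\mathrm{der}}(\Q_\ell)$ acts unipotently on $H^1(X(K),k)$.
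\end{lemma}

\begin{proof}
The group $D^1=G^{\mathrm{der}}(\Q_\ell)$ is the group of elements of reduced norm
one in a division algebra of degree $3$. We use two theorems of Boyer on the
Lubin--Tate tower of height $3$. First, a representation of the division algebra
with supercuspidal Jacquet--Langlands transfer appears in the
$\overline\Q_p$-cohomology only in degree $2$ \cite[Thm.~2.3.5]{Bo09}. As $3$ is
prime, all other irreducible representations are characters. Second, the
$\overline\Z_p$-cohomology is torsion-free \cite{Bo23a}.

It follows that $D^1$ acts trivially on $H^0$ and $H^1$ of that tower with
$\F_p$-coefficients, and dually on $H^4_c$ and $H^3_c$. The Lubin--Tate and Drinfeld
towers have equivariantly isomorphic compactly supported cohomology \cite{Fa}.
Taking invariants under a pro-$\ell$ group and dualising, we find that $D^1$ acts
trivially on $H^0$ and $H^1$ of the Drinfeld covering of level $K_\ell$. Now apply
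the Hochschild--Serre spectral sequence of the uniformisation.
\end{proof}

\section{Harmonic automorphic forms}

\subsection{Preliminaries}
Throughout this section $(\chi,\psi)$ is a theta pair with $\psi=\chi\omega^{-2}$ on
$G_{F_u}$ for all $u\in\Sigma$. We put $\rho=\rho(\chi,\psi)$ and $R=\cO/p^m$.

Fix an isomorphism $\C\cong\overline\Q_p$. Choose a unitary Hecke character $\mu$ of
$F$, unramified at $\Sigma\cup\overline\Sigma$, with $\mu|_{\A^\times}=\delta$ and
$\mu_\infty(z)=z/\sqrt{z\bar z}$. The character $\mu|\cdot|^{-1/2}$ is algebraic.
Let $a_w\in\cO^\times$ be its value on $\varpi_w$, for each split $w\nmid p$ at
which it is unramified. Since $a_wa_{\bar w}=\ell$, its mod $p$ Galois character
$\chi_1$ satisfies $\chi_1\chi_1^c=\omega^{-1}$. By Lemma~\ref{basic}(2), using
Teichm\"uller lifts, it costs nothing to twist $\rho$ by $\chi_1/\chi$. So we assume
that $\chi=\chi_1$.

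For $\Sigma'\subseteq\Sigma$, consider the algebra that has the invariants of $D$ at
$\Sigma'\cup\overline{\Sigma'}$ and splits elsewhere. As $3$ is odd, it has
involutions of the second kind of signatures $(2,1)$ and $(3,0)$ \cite[\S2]{Cl}. Let
$G^+_{\Sigma'}$ and $G^-_{\Sigma'}$ be the corresponding inner forms of
$G=G^+_\Sigma$. They are unique by the Hasse principle, and quasi-split at all
non-split primes. We identify the local groups wherever the algebras agree. Such
identifications are unique up to conjugation, which we suppress. Put
\[\cA_{\Sigma'}=C^\infty\bigl(G^-_{\Sigma'}(\Q)\backslash
G^-_{\Sigma'}(\A^\infty),R\bigr).\]
For $\Sigma'\neq\emptyset$, let $\cH_{\Sigma'}=\varinjlim_KH^1(X(K),R)$, formed with
the Shimura varieties of $G^+_{\Sigma'}$.

Let $f$ be a vector in $\cA_{\Sigma'}$ or $\cH_{\Sigma'}$, and let
$u\in\Sigma\setminus\Sigma'$ lie over $\ell$. We call $f$ \emph{harmonic at $u$} if
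it is fixed by the standard maximal compact subgroup at $\ell$, and
\[\nabla_{u,a_u}f=0,\qquad S_uf=a_u^3f.\]
We call $f$ \emph{good} if it is harmonic at every $u\in\Sigma\setminus\Sigma'$, and
lies at some finite level in the localisation at the maximal ideal $\m$ of $\rho$.
By Lemma~\ref{basic}, the groups $H^0(X(K),R)_\m$ vanish and the groups
$H^1(X(K),R)_\m$ inject into $\cH_{\Sigma'}$.

\subsection{From definite groups to Shimura varieties}\label{DI}

\begin{prop}\label{up}
Let $u\in\Sigma\setminus\Sigma'$ lie over $\ell$, and let $f\in\cA_{\Sigma'}$ be good.
Then there is a good $\xi\in\cH_{\Sigma'\cup\{u\}}$ with
$(\ell^3-1)^2\Ann(\xi)\subseteq\Ann(f)$.
\end{prop}

\begin{proof}
Apply \S\ref{drinfeld} to $G^+_{\Sigma'\cup\{u\}}$, so that $G^-=G^-_{\Sigma'}$. Write
$a=a_u$ and $\Theta=\Theta_{\bar u}$. The operator $\phi$ has slope zero. Its fixed
vectors form a three-dimensional space over $F_u=\Q_\ell$, on which $G^-(\Q_\ell)$
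acts through its component at $u$.

We recall the special fibre of $\cM$ (\cite{Dr}, \cite{Mu}, \cite[Ch.~3]{RZ96}). Its
irreducible components are the loci $Z_j(L)$ on which $\Lambda_j$ is spanned by a
given lattice $L\subset F_u^3$, with $Z_{j+3}(\ell L)=Z_j(L)$. Each is the blow-up of
$\mathbb P^2$ at all its $\F_\ell$-points. The double curves on it are the exceptional
curves and the strict transforms of the rational lines. Every double curve has the
form
\[C=Z_j(L_0)\cap Z_{j+2}(L_2),\qquad L_0/L_2\cong\F_\ell^2.\]
It meets each of the $\ell+1$ components $Z_{j+1}(L_1)$ with
$L_0\supsetneq L_1\supsetneq L_2$ transversally in one point.

The perfection of $C$ is that of the projective line of choices of $\Lambda_{j+1}$.
In this parametrisation $\cL_j,\cL_{j+1},\cL_{j+2}$ have degrees $0,\ell^{-1},-1$.
By \eqref{Yj}, the degrees of $Y_j,Y_{j+1},Y_{j+2}$ on $C$ are proportional to
$-1,\ell+1,-\ell$. The middle degree is $\ell+1$, so
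\[C\cdot Z_j(L_0)=-1,\qquad C\cdot Z_{j+1}(L_1)=1,\qquad C\cdot Z_{j+2}(L_2)=-\ell.\]

For small $K^\ell$, the components of $Y_j$ and $Y_{ij}$ are isomorphic to those
upstairs, so their $H^1$ vanishes. Consider the spectral sequence of the covering of
$Y$ by the $Y_j$. It shows that $H^1(Y,R)$ is a subquotient of
$\bigoplus H^0(Y_{ij},R)$, and that the kernel $E$ of
$H^2(Y,R)\to\bigoplus H^2(Y_j,R)$ is a quotient of $H^0(Y_{012},R)$. Now $\Theta$ is
induced by $\phi^{-3}$, so it preserves every component, double curve and triple
point. It therefore acts trivially on $\Div$, on $H^1(Y,R)$ and on $E$.

Let $g\in\cA_{\Sigma'}$ be any form harmonic at $u$. By \eqref{unif} we may view it
as a function of a lattice $L$ and of the remaining variables, which we omit. Define
$\operatorname{div}(g)\in\Div$ by giving $Z_j(L)$ the coefficient $a^{-j}g(L)$. This
is well defined because $g(\ell L)=a^3g(L)$. Its degree on $C$ is
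\[a^{-j-1}\Bigl(\sum g(L_1)-ag(L_0)-\ell a^{-1}g(L_2)\Bigr)=0 .\]
The double curves span $H^2$ of each component, so the cycle class of
$\operatorname{div}(g)$ lies in $E(1)$. This class is fixed by $\Theta$, while
$\Theta$ acts on $E(1)$ by $\ell^{-3}$. Hence
$(\ell^3-1)\operatorname{div}(g)\in\Div^0$.

Fix a generator of $\Z_p(1)$. By Lemma~\ref{gysin} there is a class $\tilde g$ with
$\partial\tilde g=(\ell^3-1)\operatorname{div}(g)$. Put
$\iota(g)=(\Theta-1)\tilde g$. This does not depend on $\tilde g$, because $\Theta$
is trivial on $H^1(Y,R)$. Thus $\iota$ is linear and commutes with the action of the
adelic group away from $\ell$. In particular $\xi=\iota(f)$ is good.

Finally, $\partial\xi$ is the class of $(\ell^3-1)^2\operatorname{div}(f)$. So if
$x\xi=0$, then $x(\ell^3-1)^2\operatorname{div}(f)$ lies in $H^0(Y,R)_\m=0$. As
$\operatorname{div}$ is injective, $x(\ell^3-1)^2f=0$.
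\end{proof}

\subsection{From Shimura varieties to definite groups}

\begin{prop}\label{down}
Let $\Sigma'\neq\emptyset$, and let $\xi\in\cH_{\Sigma'}$ be good. Then there is a
good $f\in\cA_{\Sigma'}$ with $\Ann(f)=\Ann(\xi)$.
\end{prop}

\begin{proof}
Choose a prime $q\equiv1\bmod p$, inert in $F$, such that $\xi$ comes from a level
$K=K_qK^q$ with $K_q$ hyperspecial. This is possible because
$F\not\subset\Q(\zeta_p)$.

We claim that $\Phi_q-1$ is invertible on $H^1(X(K),R)_\m$, for every $K^q$. The
restriction of $\chi$ to $\A^\times$ is $\omega^{-1}$ or $\omega^{-1}\delta$. It is
trivial on $\mathbb R^\times$, so it is the latter. Hence $\chi(\Frob_q)=-1$. Let
$\chi'$ be a constituent of $H^1(X(K),k)_\m$. By Corollary~\ref{shape}(1) and
Lemma~\ref{basic}(4), $\chi'$ is $\chi$ or $\chi\omega^{-1}$. So
$\chi'(\Frob_q)=-1\neq1$, and the claim follows by d\'evissage.

Let $Y$ now be the smooth projective special fibre at $q$, and let $Y^{\mathrm{ss}}$
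be its supersingular locus. The complement is the $\mu$-ordinary locus \cite{BW},
which is affine \cite{GN}. Thus $H^1(X(K),R)$ injects into $H^1(Y^{\mathrm{ss}},R)$.

Write $G^-=G^-_{\Sigma'}$. By \cite[Thm.~6.30]{RZ96} and \cite{Vo,VW},
\[Y^{\mathrm{ss}}=G^-(\Q)\backslash\bigl(\mathcal N\times G^-(\A^{q,\infty})/K^q\bigr).\]
Here the irreducible components of $\mathcal N$ are copies of the Fermat curve
$\mathcal C$ of degree $q+1$. They are permuted transitively by $G^-(\Q_q)$, with
compact open stabilisers. The operator $\tau=qV^{-2}$ on Dieudonn\'e lattices
preserves each component and fixes each point where components meet. As in
\S\ref{models}, $\tau$ induces $\Phi_q$.

Let $\widetilde Y$ be the normalisation of $Y^{\mathrm{ss}}$. The kernel of
$H^1(Y^{\mathrm{ss}},R)\to H^1(\widetilde Y,R)$ is a quotient of the functions on the
points of $\widetilde Y$ above singular points. So $\Phi_q$ acts trivially on it. By
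the claim, $H^1(X(K),R)_\m$ injects into $H^1(\widetilde Y,R)$. For small $K^q$, the
latter is a space of functions on $G^-(\Q)\backslash G^-(\A^\infty)$ with values in
the free $R$-module $H^1(\mathcal C,R)$. In the limit over $K^q$ we obtain an
embedding, equivariant away from $q$, into a finite sum of copies of $\cA_{\Sigma'}$.
Every coordinate of $\xi$ is good. Since the ideals of $R$ are totally ordered, one
coordinate has the same annihilator as $\xi$.
\end{proof}

\subsection{Theta series modulo $p^m$}\label{theta}
Let $U^-\subset G^-_\emptyset$ be the unitary group of a definite hermitian space of
rank $3$. Let $U_1$ be its centre, and put $T=U_1(\Q)\backslash U_1(\A^\infty)$. For a
character $s'$ of $T$, put $\mu'(z)=s'(z/\bar z)\mu(z)^{-2}$.

We use the following result of Rogawski (\cite[Chs.~13--14]{Ro90}, \cite{Ro92}; see
also \cite[\S\S3--4]{BC}). There is a packet of representations of $U^-(\A)$, with
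central character $s'$ and parameter
$\mu|\cdot|^{1/2}\oplus\mu|\cdot|^{-1/2}\oplus\mu'$, whose local members are as
follows.
\begin{itemize}
\item At infinity, the trivial representation.
\item At a split place $w$, the irreducible normalised induction
$(\mu_w\circ\det_{\GL_2})\times\mu'_w$.
\item At a non-split prime $\ell$, two representations $\pi^n_\ell$ and $\pi^s_\ell$.
They depend only on the local characters, and $\pi^n_\ell$ is unramified for almost
all $\ell$.
\end{itemize}
A member of the packet is automorphic exactly when its number of factors $\pi^s_\ell$
has a certain parity.

Fix an inert prime $\ell_1$. Let $\pi(s')$ be the automorphic member with component
$\pi^n_\ell$ at every non-split $\ell\neq\ell_1$.

\begin{lemma}\label{local}
Suppose that $\mu$ and $s'$ are unramified at the split place $w\nmid p$. Then the
spherical vector of $\pi(s')_w$ is killed by $\nabla_{w,a_w}$, and its Hecke
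polynomial is $(t-a_w)(t-\ell a_w)(t-\ell^2s'(S_w)a_w^{-2})$.
\end{lemma}

\begin{proof}
The polynomial is read off from the inducing characters. Put $a=a_w$ and
$y=s'(S_w)a^{-3}$. Let $\GL_3(F_w)$ act on functions on $F_w^3\setminus\{0\}$ by
$(g\varphi)(x)=a^{\operatorname{val}\det g}\varphi(g^{-1}x)$. Let $\varphi$ take the
value $y^{-j}$ on $\ell^jL_0\setminus\ell^{j+1}L_0$. Then $\varphi$ is an eigenvector
of $T_w^{(1)},T_w^{(2)},T_w^{(3)}$, with eigenvalues
\[a(\ell+1+\ell^2y),\qquad a^2\bigl(1+(\ell^2+\ell)y\bigr),\qquad a^3y.\]
These give the same polynomial. So $\pi(s')_w$ is the spherical irreducible quotient
of the representation generated by $\varphi$, and it is enough to show that
$\nabla_{w,a}\varphi=0$. By homogeneity we may evaluate at
$x\in L_0\setminus\ell L_0$. If $x\in L_2$ the value is $a(\ell+1)-a-\ell a=0$.
Otherwise it is $a(1+\ell y)-a-\ell ay=0$.
\end{proof}

These forms do not satisfy $S_uf=a_u^3f$ in characteristic zero, since $a_u$ has
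complex absolute value $\ell^{1/2}$. We now obtain that equation modulo $p^m$.

\begin{theorem}\label{base}
For every $m\geq1$ there is a good $f\in\cA_\emptyset$ whose annihilator in
$R=\cO/p^m$ is zero.
\end{theorem}

\begin{proof}
The character $\bar s=\psi\chi^2\omega^2$ satisfies $\bar s\bar s^c=1$. As in the proof
of Lemma~\ref{basic}(2), it comes from a character of $T$ through $x\mapsto x/\bar x$.
Let $s$ be the Teichm\"uller lift of that character. By hypothesis $\bar s=\chi^3$ on
$G_{F_u}$ for $u\in\Sigma$. So $s$ is unramified at $u$, and
$y_u=a_u^3s(S_u)^{-1}$ is congruent to $1$ modulo the maximal ideal of $\cO$.

\emph{Choice of level.} Choose $K=\prod K_\ell\subset U^-(\A^\infty)$, standard maximal
compact below $\Sigma$ and at almost all primes, such that $\pi(s)^K\neq0$. We require
that both members of the packet at $\ell_1$ have $K_{\ell_1}$-fixed vectors, and that
$K_{\ell_1}$ have torsion-free image in the adjoint group. Suppose that $s'/s$ is
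trivial on the maximal compact subgroup of $U_1(\Q_\ell)$. Then
$\pi(s')_\ell^{K_\ell}\neq0$. Indeed, at a non-split prime the local packet is
unchanged, and at a split prime the restriction to $\GL_3(\Z_\ell)$ is unchanged.

Let $r$ be the integer of Lemma~\ref{primes} below, and put
\[d=3^r\cdot\#\bigl(U^-(\Q)\backslash U^-(\A^\infty)/K\bigr).\]
Choose $n\geq1$ with $y_u^{p^n}\equiv1\bmod p^{dm}$ for all $u\in\Sigma$. That lemma
gives a set $Q$ of at most $r$ places and a homomorphism
$\kappa:T\to\Delta=(\Z/p^n)^\Sigma$. We take $Q$ prime to $p$, to the primes below
$\Sigma$, and to the primes at which $K$, $\mu$ or $s$ is ramified. Define
$K_1(Q)\subset K$ by imposing the level $K_1(w)$ of \S\ref{parahoric} at each $w\in Q$.

\emph{A module of bounded rank.} For $K'\subseteq K_1(Q)$, let $M(K')$ be the module of
functions
\[U^-(\Q)\backslash U^-(\A^\infty)/K'\to\cO[\Delta]\]
with central character $s\kappa$. Suppose that a central $z$ fixes a double coset, say
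$zg=\gamma gk'$. The image of $\gamma$ in the adjoint group has finite order, so it is
trivial by the choice of $K_{\ell_1}$. Thus $z$ is the product of a rational central
element and a central element of $K'$, and $s\kappa(z)=1$. It follows that $M(K')$ is
finite free over $\cO[\Delta]$, and that its formation commutes with base change.

Localise $M(K_1(Q))$ at the maximal ideal $\n$ generated by the following: the maximal
ideal of $\cO[\Delta]$; the ideal $\m$; and the elements $V_w^{(1)}-2a_w$ and
$V_w^{(2)}-a_w^2$ for $w\in Q$. The result $M_\n$ is a direct summand, hence free, of
rank $e$ say. Specialise along the trivial character of $\Delta$. By
Lemma~\ref{jacquet}(2), every automorphic representation that then contributes is
unramified at each $w\in Q$, and its $K_1(w)$-invariants have dimension at most $3$.
Hence $e\leq d$.

\emph{Vanishing of minors.} The operators $\nabla_{u,a_u}$, for $u\in\Sigma$, define a
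linear map
\[\nabla:M_\n\to\bigoplus_{u\in\Sigma}M(K_u'),\]
where $K_u'\subset K_1(Q)$ is parahoric at $u$. Let $\beta$ be any
$\overline\Q_p$-valued character of $\Delta$. It is residually trivial. By Lemmas
\ref{local} and \ref{jacquet}(1), the representation $\pi(s\cdot\beta\circ\kappa)$
supplies a non-zero vector in the kernel of the specialisation of $\nabla$ at $\beta$.
Thus $e\geq1$, and every $\beta$ kills every $e\times e$ minor of $\nabla$. So these
minors vanish in $\cO[\Delta]$.

Now specialise along the map $\cO[\Delta]\to\cO/p^{dm}$ that sends $\kappa(S_u)$ to
$y_u$. After this, $S_u$ acts by $a_u^3$. Lift the matrix of $\nabla$ to $\cO$ and put
it in Smith normal form. The product of its $e$ elementary divisors is divisible by
$p^{dm}$, so one of them is divisible by $p^m$. The corresponding basis vector, reduced
modulo $p^m$, is a form $f_0$ on $U^-$ with zero annihilator. It is harmonic at $\Sigma$
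and lies in the localisation at $\m$.

It remains to pass to $G^-=G^-_\emptyset$. Choose a product level $\widetilde K$ for
$G^-$, maximal compact below $\Sigma$, whose intersection with $U^-(\A^\infty)$ fixes
$f_0$. Put $f(\gamma hk')=f_0(h)$ for $\gamma\in G^-(\Q)$, $h\in U^-(\A^\infty)$ and
$k'\in\widetilde K$, and let $f$ vanish elsewhere. This is well defined because
$\Q_{>0}\cap\widehat\Z^\times=1$. At a split prime, $G^-(\Q_\ell)$ is the direct product
of $U^-(\Q_\ell)$ and a central subgroup. So $f$ inherits the properties of $f_0$.
\end{proof}

\section{The cohomology outside the middle degree}

\subsection{Vanishing}

\begin{theorem}\label{vanishing}
If $H^i(X(K),\cF_V)_\m\neq0$ with $i\neq2$, then $\m$ has an associated representation,
and it is on the list for degree $i$ in Theorem~\ref{A}.
\end{theorem}

\begin{proof}
For a theta pair, $\theta=\psi/\chi$ satisfies $\theta\theta^c=\omega^{-1}$. So
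$\theta^c=\omega^{-2}$ on $G_{F_u}$ if and only if $\theta=\omega$ on $G_{F_u}$. By
Poincar\'e duality, as in Lemma~\ref{basic}(1), we may therefore assume that $i\leq1$.
We may also assume that $\m$ is not of trivial type. Lemma~\ref{basic}(3) then shows
that $i=1$, and that $H^1(X(K),k)_\m\neq0$ for all sufficiently small $K$.

Take $K_\ell$ to be a pro-$\ell$ principal congruence subgroup for each $\ell$ below
$\Sigma$. By Lemma~\ref{unipotent}, $H^1(X(K),k)_\m$ contains a non-zero vector fixed by
all the groups $G^{\mathrm{der}}(\Q_\ell)$. It therefore contains an eigenvector for
$\prod G(\Q_\ell)$, whose character has the form $\lambda_\Sigma\circ\nu$. The compact
group $\prod(\cO_F\otimes\Z_\ell)^\times$ embeds in
$F^\times\backslash\A_F^{\infty,\times}$. So the restriction of $\lambda_\Sigma$ to it
extends to a global character $\lambda$. Take the cup product with
$\lambda^{-1}\circ\nu$; the conclusion of the theorem is invariant under the resulting
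twist. Using Lemma~\ref{basic}(3) again, we may now assume that $K_\ell$ is maximal
compact for every $\ell$ below $\Sigma$.

Choose a simple submodule $W$ of $H^1(X(K),k)_\m$, with characters $\chi,s,\psi$ as in
Corollary~\ref{shape}. Then $(\chi,\psi)$ is a theta pair and
$\rho_\m=\rho(\chi,\psi)$. Let $u\in\Sigma$. The character $s$ is unramified at $u$
because the level is maximal, and $\chi$ is unramified at $u$ by Lemma~\ref{gysin}.
Proposition~\ref{ruled} gives $\chi(\Frob_u)^3=s(\Frob_u)$. Hence
$\psi=s\chi^{-2}\omega^{-2}=\chi\omega^{-2}$ on $G_{F_u}$.
\end{proof}

\subsection{Non-vanishing}

\begin{theorem}\label{nonvanishing}
Each representation on the list for degree $i$ in Theorem~\ref{A} occurs in degree $i$
with constant coefficients. If it is on the list for degree $1$ and is not of trivial
type, then no fixed power of $p$ kills $H^1(X(K),\cO/p^m)_\m$ for all $K$ and $m$.
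\end{theorem}

\begin{proof}
By duality we may again assume that $i\leq1$. The case $i=0$ is Lemma~\ref{basic}(2).

Let $K_p$ be a deep principal congruence subgroup. Choose a homomorphism $K_p\to\F_p$
that is non-trivial on $K_p\cap G^{\mathrm{der}}(\Q_p)$. It defines a class in
$H^1(X(K),\F_p)$, which is non-zero by strong approximation. Each $T_w^{(i)}$ acts on
this class by its degree. So $1\oplus\omega^{-1}\oplus\omega^{-2}$ occurs in degree $1$,
and by twisting so does every representation of trivial type.

In the remaining case we are in the situation of Section 2. Write
$\Sigma=\{u_1,\dots,u_h\}$ and $\Sigma_j=\{u_1,\dots,u_j\}$. Start with the form of
Theorem~\ref{base}, and apply Propositions \ref{up} and \ref{down} alternately. This
gives good vectors in
\[\cA_\emptyset,\quad\cH_{\Sigma_1},\quad\cA_{\Sigma_1},\quad\cH_{\Sigma_2},
\quad\dots,\quad\cH_\Sigma .\]
Put $b=\prod(\ell^3-1)^2$, the product being over the primes below $\Sigma$. The last
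vector $\xi$ satisfies $b\Ann(\xi)=0$ in $\cO/p^m$. Thus $p^j\xi\neq0$ whenever
$j+\operatorname{val}_p(b)<m$. Since $b$ does not depend on $m$, this proves the second
assertion. By d\'evissage, $H^1(X(K),k)_\m\neq0$ for some $K$.
\end{proof}

This completes the proof of Theorem~\ref{A}.

\begin{proof}[Proof of Theorem~\ref{B}]
Take $\chi=\chi_1$ as in Section 2. By the Grunwald--Wang theorem (with no constraint on
the order), there is a character $\lambda:G_F\to k^\times$ equal to $\chi^3$ at each
$u\in\Sigma$ and trivial at each $\bar u$. We may also prescribe $\lambda$ at both places
above one further split prime. Then $\psi=(\lambda/\lambda^c)\chi^{-2}\omega^{-2}$ gives a
theta pair satisfying the condition, and $\psi/\chi$ takes infinitely many values as
$\lambda$ varies.

The module $H^1(X,\cO)$ is torsion-free, so it vanishes by \cite[Thm.~15.3.1]{Ro90}.
Hence $H^1(X,\cO/p^m)=H^2(X,\cO)[p^m]$, and (1) follows from Theorem~\ref{nonvanishing}.

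If $p\geq5$, then $\omega^2\neq1$, and Lemma~\ref{basic}(4) shows that $\rho(\chi,\psi)$
determines the pair $(\chi,\psi)$. If it occurred in degree $3$ as well as in degree $1$,
then $\omega^3$ would be trivial on $G_{F_u}$ for every $u\in\Sigma$. This proves (2).
\end{proof}

\section{Lemmas on auxiliary primes}

This section contains the two lemmas used in the proof of Theorem~\ref{base}. We keep the
notation of \S\ref{theta}.

\subsection{Characters of the centre}

\begin{lemma}\label{primes}
There is an integer $r$ with the following property. Given $n\geq1$ and a finite set of
primes to be avoided, there are a set $Q$ of at most $r$ places of $F$, lying over
distinct split primes, and a continuous homomorphism $\kappa:T\to(\Z/p^n)^\Sigma$, such
that:
\begin{enumerate}
\item each $w\in Q$ has norm congruent to $1$ modulo $p^n$, and
$\psi(\Frob_w)\neq\chi(\Frob_w)$;
\item on the maximal compact subgroup $\mathcal U$ of $U_1(\A^\infty)$, the map $\kappa$
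factors through $\prod_{w\in Q}(\cO_F/w)^\times$;
\item the elements $\kappa(S_u)$, for $u\in\Sigma$, form the standard basis.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a finite set $P\supseteq\Sigma$ of places over distinct split primes, such that
$\mathcal U$ and the $S_v$ with $v\in P$ generate $T$. Then
$T=(\mathcal U\times\Z^P)/E$, for a finitely generated group $E\subset F^\times$ of
elements of norm one. This group has no $p$-torsion, and $E/E^p$ embeds in
$F^\times/F^{\times p}$. Put $r=\dim E/E^p$.

Let $F'$ be the compositum of $F(\zeta_{p^n})$ and the field cut out by $\psi/\chi$. It
is abelian over $F$. If $x\in E\setminus E^p$, then $F(x^{1/p})/F$ is not Galois, because
$\zeta_p\notin F$. So $x^{1/p}\notin F'$. By Lemma~\ref{basic}(4), there is
$g\in G_{F(\zeta_{p^n})}$ with $\psi(g)\neq\chi(g)$. Multiplying $g$ by an element of
$G_{F'}$ if necessary, we may assume that it moves $x^{1/p}$. Chebotarev's theorem gives
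infinitely many split places $w$ that satisfy (1) and at which $x$ is not a $p$-th power.

After at most $r$ such choices, the map
\[E\otimes\Z/p^n\to\prod_{w\in Q}(\cO_F/w)^\times\otimes\Z/p^n\]
is injective modulo $p$. It is a map of free $\Z/p^n$-modules, so it is split injective.
Define $\kappa$ on $\Z^P$ to be the projection onto $(\Z/p^n)^\Sigma$. Use the splitting
to define it on $\mathcal U$ so that it kills $E$.
\end{proof}

\subsection{Representations of $\GL_3(F_w)$}\label{parahoric}
Let $w\in Q$ lie over $q$. Let $K_1(w)\subset\GL_3(\Z_q)$ consist of the matrices whose
last row is congruent to $(0,0,1)$ modulo $q$. Let $V_w^{(1)}$ and $V_w^{(2)}$ be the
operators of the double cosets of $\diag(q,1,1)$ and $\diag(q,q,1)$.

For an admissible representation $\pi$ over $\overline\Q_p$, let $J(\pi)$ be the normalised
Jacquet module for the upper parabolic subgroup of type $(2,1)$. We use the following
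standard facts \cite[\S\S6--7]{BK}. The operators $V_w^{(i)}$ commute. The part of
$\pi^{K_1(w)}$ on which $V_w^{(2)}$ is invertible maps isomorphically onto the invariants
of $\GL_2(\Z_q)\times(1+q\Z_q)$ in $J(\pi)$. On a subquotient $\pi'\otimes\chi_3$, with
$\pi'$ unramified of Satake parameters $\alpha_1,\alpha_2$, we have
\[t^2-V_w^{(1)}t+qV_w^{(2)}=(t-q\alpha_1)(t-q\alpha_2).\]
Congruences below are modulo the maximal ideal of $\overline\Z_p$. Recall that $q\equiv1$.

\begin{lemma}\label{jacquet}
\begin{enumerate}
\item If $s'$ is at most tamely ramified at $w$, then $\pi(s')_w^{K_1(w)}$ contains an
eigenvector with eigenvalues $V_w^{(1)}\equiv2a_w$ and $V_w^{(2)}\equiv a_w^2$.
\item Let $\pi$ be irreducible with central character $s_w$, and suppose that
$\pi^{K_1(w)}$ contains such an eigenvector. Then $\pi$ is unramified and
$\dim\pi^{K_1(w)}\leq3$.
\end{enumerate}
\end{lemma}

\begin{proof}
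(1) The Jacquet module has $(\mu_w\circ\det)\otimes\mu_w'$ as a quotient. For this quotient
the roots $q\alpha_i$ are $a_w$ and $qa_w$.

(2) The module $J(\pi)$ has an irreducible subquotient $\pi'\otimes\chi_3$ with $\pi'$
unramified and $q\alpha_1\equiv q\alpha_2\equiv\chi(\Frob_w)$. The central character shows
that $\chi_3$ is unramified, and that $\alpha_3=\chi_3(q)$ satisfies
$q\alpha_3\equiv\psi(\Frob_w)$. Since $\psi(\Frob_w)\neq\chi(\Frob_w)$, neither
$\alpha_3/\alpha_1$ nor $\alpha_3/\alpha_2$ lies in $q^\Z$.

By \cite{Ze}, it follows that $\pi=\pi''\times\chi_3$, where $\pi''$ is an irreducible
subquotient of the principal series with parameters $\alpha_1,\alpha_2$. By the geometric
lemma, the only subquotient of $J(\pi)$ with last factor $\chi_3$ is $\pi''\otimes\chi_3$.
So $\pi''=\pi'$, and $\pi$ is unramified. Finally, $\pi^{K_1(w)}$ is fixed by the parahoric
subgroup $\Z_q^\times K_1(w)$. The invariants of that subgroup in an unramified principal
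series have dimension $3$.
\end{proof}

\end{document}
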